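\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hess}{Hess}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\db}{\bar\partial}

\title{Gaussian fluctuations up to the edge for orthogonal polynomial ensembles in several variables}
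\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the determinantal point process on $\R^d$ or $\C^d$ given by the polynomials of degree at most $k$ and a weight $e^{-kQ}$. The potential $Q$ is smooth and uniformly convex, and no symmetry is assumed. We find the limiting variance of a smooth linear statistic, including the contribution of the edge, and prove a central limit theorem. The edge contribution is that of a family of Gaussian free fields on holomorphic discs. As a consequence, the variance is the second derivative of the free energy, as predicted by Berman. Without convexity this prediction can fail in every dimension.
\end{abstract}

\section{Introduction}

The global fluctuations of orthogonal polynomial ensembles in one variable are described by the Gaussian free field. On the real line, the limiting variance of a linear statistic is an $H^{1/2}$ norm \cite{J}. In the plane, it is the sum of a Dirichlet integral over the droplet (the region filled by the particles) and an $H^{1/2}$ norm on its boundary \cite{RV,AHM,LS}.

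The same ensembles make sense in $d$ real or complex variables. Their limiting density and large deviations are known in great generality \cite{B1,BBW,B2}. On complex manifolds, Berman \cite{B3} proved a central limit theorem for test functions supported in the bulk of the droplet. In the outlook of that paper he proposed that, for test functions that meet the boundary, the variance should be the second derivative of the limiting free energy, when this derivative exists. The real difficulty is the variance: for $d\ge2$ it typically diverges, and asymptotic normality then follows from \cite{Sosh}.

To our knowledge, for $d\geq2$ the variance with its edge contribution has been found only in the presence of a symmetry or a product structure. Ioos \cite{Io} treated partial Bergman kernels defined by a holomorphic circle action, and found an $H^{1/2}$ term along the orbits. Bardenet and Hardy \cite{BH} treated product measures on a cube and their perturbations, for a different ordering of the monomials. See also \cite{ADM} for kernel asymptotics in a model with a quadratic potential. For a general potential there is no circle action, and there is no Riemann map to replace it.

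In this paper we solve the problem for all smooth uniformly convex potentials on $\R^d$ and $\C^d$. A variational problem produces a family of loops, each of which bounds a holomorphic disc with a simple pole. These loops are the orbits of a hidden circle action, which need not preserve either $Q$ or the complex structure. Our main result says that the edge contribution is the average of the $H^{1/2}$ norms along the loops. This proves Berman's formula in the convex case. We also show that some hypothesis on $Q$ is necessary. We do not characterize all potentials for which the formula holds, and we do not treat hard walls.

Our aim of avoiding kernel asymptotics at the edge comes from the work of Duits \cite{Du} on an interlacing particle system. He writes the observable as a linear statistic, and uses the reproducing property of the kernel and a summation by parts to bring the variance into closed form before taking any limit. The kernel then never has to be analyzed near the boundary, and the answer is read off in coordinates defined by a critical point. In our setting there is no contour integral for the kernel. Its place is taken by an exact identity (Proposition~\ref{prop:key}), which together with convexity forces the recurrence matrices of the orthogonal polynomials to commute asymptotically.

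We borrow several other ideas. Recurrence coefficients were used to study fluctuations in \cite{BD}. In one real variable, convexity was used to control them in \cite{Ma,KRV}. Our loops are a variant of Lempert's extremal discs \cite{Le}, the discs of complex interpolation \cite{CS} and the extremal ellipses of \cite{BLM}. For their symplectic properties and their relation to droplets, see \cite{Do,RW}. The facts about them that we need are proved below.

\section{Statement of results}

\subsection{The model}

Let $V=\R^d$ (the \emph{real case}) or $V=\C^d$ (the \emph{complex case}), with coordinates $z_1,\dots,z_d$. We write $u\cdot v=\sum u_jv_j$, without conjugation. Let $Q:V\to\R$ be smooth, and assume that its real Hessian satisfies
\begin{equation}\label{eq:convex}
\kappa\le \Hess Q\le \kappa^{-1}
\end{equation}
for some $\kappa>0$. This is relaxed in Remark~\ref{rem:hess}. Put $G_j=\partial Q/\partial z_j$, where in the complex case this is the holomorphic derivative. In both cases $G=(G_j)$ is Lipschitz and
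\begin{equation}\label{eq:mono}
\Re\,(z-w)\cdot(G(z)-G(w))\ge\tfrac\kappa2|z-w|^2 .
\end{equation}

Let $\PP_k$ be the space of complex polynomials in $z_1,\dots,z_d$ of degree at most $k$, and let $N_k=\binom{k+d}{d}$ be its dimension. We consider $N_k$ random points $x_i\in V$ with density proportional to
\begin{equation}
\big|\det (x_i^\alpha)_{1\le i\le N_k,\ |\alpha|\le k}\big|^2\prod_i e^{-kQ(x_i)} .
\end{equation}
The linear statistic of a real function $\phi$ is $X_\phi=\sum_i\phi(x_i)$.

\subsection{Extremal loops}

Integrals over the unit circle $\T$ are with respect to normalized arc length.

\begin{definition}
For $a\in\C^d$ let
\[
\FF_a=\{f\in L^2(\T;V)\mid \hat f(1)=a,\ \hat f(n)=0\text{ for }n\ge2\}.
\]
Let $f_a$ be the minimizer of $\int_\T Q(f)$ over $\FF_a$, and let $J(a)$ be the minimum. Put
\[
\Phi(a)=f_a(1),\qquad \xi=\partial J/\partial a,\qquad I(a)=a\cdot\xi(a).
\]
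\end{definition}

Each $f_a$ extends holomorphically to $|\zeta|>1$, with at most a simple pole at infinity. In the real case $f_a(\zeta)=a\zeta+b+\bar a\zeta^{-1}$ is an ellipse.

For a function $u$ on $\C^d$ we write $u_{[n]}(a)=\int_\T u(\zeta a)\zeta^{-n}$, and we say that $u$ has \emph{weight} $n$ if $u=u_{[n]}$.

\begin{proposition}\label{prop:loops}
The minimizer $f_a$ exists, is unique and is continuous. The functions $\Phi$ and $J$ are smooth, and $f_a(\zeta)=\Phi(\zeta a)$ and $J(\zeta a)=J(a)$ for $\zeta\in\T$. The map $\xi$ is Lipschitz, and
\begin{equation}\label{eq:monoJ}
2\Re\,(a-b)\cdot(\xi(a)-\xi(b))\ge\kappa|a-b|^2 .
\end{equation}
Moreover, $\Psi=G\circ\Phi$ satisfies
\begin{equation}\label{eq:EL}
\Psi_{[-1]}=\xi,\qquad \Psi_{[0]}=0,\qquad\text{and in the complex case }\Psi_{[n]}=0\text{ for all }n\ge0 .
\end{equation}
\end{proposition}

Since $J$ is invariant under $\T$, the function $I$ is real, and $I(ra)=\frac r2\frac{d}{dr}J(ra)$. By \eqref{eq:monoJ} we have $I(a)\ge\kappa|a|^2/2$, and $I$ has positive radial derivative away from the origin. So the level sets $\{I=\tau\}$, $\tau>0$, are smooth spheres. We define a measure $\lambda$ on $\C^d$, and $\T$-invariant measures $\nu_\tau$ on $\{I=\tau\}$ that are continuous in $\tau$, by
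\begin{equation}\label{eq:lambda}
\lambda=\pi^{-d}\det\Big(\frac{\partial^2J}{\partial a_i\partial\bar a_j}\Big)\,da=\int_0^\infty\nu_\tau\,\frac{\tau^{d-1}\,d\tau}{(d-1)!}.
\end{equation}
Here $da$ is Lebesgue measure. We write $\nu=\nu_1$.

\begin{proposition}\label{prop:moments}
The measure $\nu_\tau$ is the only finite measure on $\C^d$ with compact support such that, for all multi-indices $\alpha,\beta$,
\begin{equation}\label{eq:moments}
\int a^\alpha\xi(a)^\beta\,d\nu_\tau=\delta_{\alpha\beta}\,\frac{\alpha!\,(d-1)!}{(|\alpha|+d-1)!}\,\tau^{|\alpha|}.
\end{equation}
In particular it is a probability measure.
\end{proposition}

\begin{proposition}\label{prop:sympl}
In the complex case, $\Phi$ is a diffeomorphism of $\C^d$ onto an open set, and $\Phi^*(\partial\db Q)=\partial\db J$.
\end{proposition}

\subsection{The limit shape}

Let $\mu$ be the image under $\Phi$ of the restriction of $\lambda$ to $\{I\le1\}$. Its mass is $1/d!$, and its support is $S=\Phi(\{I\le 1\})$.

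\begin{theorem}\label{th:macro}
For bounded continuous $\phi$ we have $\lim_{k\to\infty}k^{-d}\,\EE X_\phi=\int\phi\,d\mu$.
\end{theorem}

The existence of this limit is known \cite{B1,BBW}; the theorem describes it in terms of the loops. In the complex case, write $Q_{i\bar j}=\partial_i\db_jQ$. Then Proposition~\ref{prop:sympl} shows that the droplet $S$ is a smoothly embedded closed ball, on which $\mu$ has density $\pi^{-d}\det(Q_{i\bar j})$. The loops $f_a$ with $I(a)=1$ foliate $\partial S$.

\subsection{Gaussian fluctuations}

In the complex case, the norm of a $(0,1)$-form $\theta=\sum\theta_jd\bar z_j$ in the metric $(Q_{i\bar j})$ is
\begin{equation}\label{eq:norm}
|\theta|_Q^2=\max_{\eta\in\C^d}\Big(2\Re\sum_j\theta_j\bar\eta_j-\sum_{i,j}Q_{i\bar j}\eta_i\bar\eta_j\Big).
\end{equation}
We define
\begin{equation}\label{eq:sigma}
\sigma_Q^2(\phi)=\frac1{(d-1)!}\int\sum_{n\ge1}n\,\big|\widehat{\phi\circ f_a}(n)\big|^2\,d\nu(a)+
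\begin{cases}0,&V=\R^d,\\[2pt] \int|\db\phi|_Q^2\,d\mu,&V=\C^d.\end{cases}
\end{equation}
The sum over $n$ equals $\frac1{4\pi}$ times the Dirichlet integral of the harmonic extension of $\phi\circ f_a$ to the disc. So the first term is the variance of independent Gaussian free fields, one for each disc, averaged with respect to $\nu$. The second term is the bulk variance of \cite{B3}.

Our main result is the following.

\begin{theorem}\label{th:main}
Assume \eqref{eq:convex}, and let $\phi$ be a real $C^1$ function on $V$ with compact support. Then $k^{1-d}\var X_\phi\to\sigma_Q^2(\phi)$, and for $t\in\R$
\[
\lim_{k\to\infty}\EE\exp\Big(it\,\frac{X_\phi-\EE X_\phi}{k^{(d-1)/2}}\Big)=e^{-t^2\sigma_Q^2(\phi)/2}.
\]
\end{theorem}

The support of $\phi$ may contain all of $S$. The next theorem gives a strong Szeg\H o theorem and Berman's formula.

\begin{theorem}\label{th:free}
Assume \eqref{eq:convex}, and let $\phi\in C_c^\infty(V)$ be real. For every real sequence $t_k=o(k)$,
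\begin{equation}\label{eq:szego}
\log\EE\, e^{t_k(X_\phi-\EE X_\phi)}=\tfrac12\big(\sigma_Q^2(\phi)+o(1)\big)\,t_k^2\,k^{d-1}.
\end{equation}
Moreover, the free energy
\begin{equation}\label{eq:F}
F(t)=\lim_{k\to\infty}k^{-d-1}\log\EE\, e^{ktX_\phi}
\end{equation}
is $C^2$ near $t=0$, and $F''(0)=\sigma_Q^2(\phi)$.
\end{theorem}

\begin{remark}
For $Q=|z|^2/2$ on $\R^d$ we have $\Phi(a)=2\Re a$, and $\nu$ is uniform on the unit sphere. For $Q=|z|^2-c\Re (z\cdot z)$ on $\C^d$, with $-1<c<1$, we have $\Phi(a)=a+c\bar a$ and $J=(1-c^2)|a|^2$. For $d=1$ there is a single loop up to rotation, and \eqref{eq:sigma} is the variance in \cite{J,RV,AHM}.
\end{remark}

Smoothness of $F$ alone does not suffice. For $d=1$ this is shown by the spectral gaps of \cite{ACC}, and the same mechanism works in every dimension.

\begin{proposition}\label{prop:counter}
For every $d$ there are a smooth $Q$ on $\C^d$, equal to $|z|^2$ outside a compact set, and a real $\phi\in C_c^\infty(\C^d)$, such that $F$ is smooth near $0$ but $k^{1-d}\var X_\phi$ has no limit.
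\end{proposition}

\subsection{Determinantal structure}

The process is determinantal, and its kernel is that of the orthogonal projection $K$ of $L^2(V,e^{-kQ})$ onto $\PP_k$. We identify functions with multiplication operators, and write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Since $K^2=K$,
\begin{equation}\label{eq:var}
\var X_\phi=\tfrac12\|[\phi,K]\|_2^2=\|(1-K)\phi K\|_2^2 .
\end{equation}
Let $\HH_m=\PP_m\ominus\PP_{m-1}$, let $\Pi_m$ be the projection onto $\HH_m$, and let $h_m=\dim\HH_m=\binom{m+d-1}{d-1}$. Instead of pointwise asymptotics for $K$, we use the following result on the blocks $\Pi_{m+n}\phi\Pi_m$. For $\phi=z_j$ these are the recurrence matrices of the orthogonal polynomials.

\begin{theorem}\label{th:blocks}
Let $m=m(k)$ satisfy $m/k\to\tau\in(0,1]$, let $n\in\Z$, and let $\phi:V\to\C$ be continuous with at most linear growth. Then
\[
\frac{\Tr\Pi_m\phi\Pi_m}{h_m}\to\int\phi\circ\Phi\,d\nu_\tau,\qquad
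\frac{\|\Pi_{m+n}\phi\Pi_m\|_2^2}{h_m}\to\int\big|(\phi\circ\Phi)_{[n]}\big|^2d\nu_\tau .
\]
\end{theorem}

\subsection{Overview of the rest of the paper}

Section~\ref{sec:geom} contains the proofs of the propositions stated above. In Section~\ref{sec:var} we compute the limiting variance, and in Section~\ref{sec:gauss} we deduce Theorems~\ref{th:main} and~\ref{th:free}. Two asymptotic ingredients are deferred. Theorems~\ref{th:blocks} and~\ref{th:macro} are proved in Section~\ref{sec:rec}, and Lemma~\ref{lem:dbar} is proved in Section~\ref{sec:dbar}.

In Sections~\ref{sec:var}, \ref{sec:rec} and~\ref{sec:dbar} we allow the weight to be $e^{-kQ_k}$. Here the smooth potentials $Q_k$ satisfy \eqref{eq:convex} with a common $\kappa$, and $Q_k-Q\to0$ uniformly together with its first two derivatives. Theorems~\ref{th:blocks} and~\ref{th:macro} are proved in this generality. We write $G^k_j=\partial Q_k/\partial z_j$. Constants $C$ do not depend on $k$.

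\section{Proof of Propositions \ref{prop:loops}, \ref{prop:moments}, \ref{prop:sympl} and \ref{prop:counter}}\label{sec:geom}

Put $\iota(a)=2\Re a$ in the real case and $\iota(a)=a$ in the complex case, and let $\iota_a(\zeta)=\iota(\zeta a)$. Then $\FF_a=\iota_a+\FF_0$.

\begin{proof}[Proof of Proposition \ref{prop:loops}]
We use the real inner product on $L^2(\T;V)$, and let $\mathbf P$ be the orthogonal projection onto $\FF_0$. The functional is continuous and uniformly convex. So it has a unique minimizer on $\FF_a$, characterized by $\mathbf P\nabla Q(f_a)=0$. This equation gives
\begin{equation}\label{eq:ab}
\kappa\|f_a-f_b\|^2\le\langle\nabla Q(f_a)-\nabla Q(f_b),f_a-f_b\rangle=\langle\nabla Q(f_a)-\nabla Q(f_b),\iota_{a-b}\rangle,
\end{equation}
and hence $\|f_a-f_b\|\le C|a-b|$. By uniqueness, $f_{\zeta a}=f_a(\zeta\,\cdot)$. Therefore $\|f_a(e^{i\theta}\cdot)-f_a\|\le C|a||\theta|$, so $f_a$ lies in the Sobolev space $W=W^{1,2}(\T;V)$ and is continuous.

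The map $(a,u)\mapsto\mathbf P\nabla Q(\iota_a+u)$ is smooth from $\C^d\times(\FF_0\cap W)$ to $\FF_0\cap W$. At the minimizer, its derivative in $u$ is $u\mapsto v=\mathbf P(Mu)$, where $M=\Hess Q(f_a)$. Pairing $v$ with $u$, and $v'$ with $u'$, gives
\[
\kappa\|u\|\le\|v\|,\qquad\kappa\|u'\|\le\|v'\|+\|M'\|_{L^2}\|u\|_\infty .
\]
Since $\|u\|_\infty\le\epsilon\|u'\|+C_\epsilon\|u\|$, we get $\|u\|_W\le C\|v\|_W$. The same bound holds for $(1-s)+sM$, uniformly in $s\in[0,1]$. By the method of continuity the derivative is invertible. The implicit function theorem and uniqueness now show that $a\mapsto f_a\in W$ is smooth. Hence $\Phi$ and $J$ are smooth, and $f_a(\zeta)=\Phi(\zeta a)$. For a family of potentials $Q-t\phi$ with $\phi\in C_c^\infty$ and $t$ small, the same argument gives joint smoothness in $(a,t)$.

In terms of Fourier coefficients, $\mathbf P\nabla Q(f_a)=0$ is the vanishing stated in \eqref{eq:EL}. It also gives
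\[
dJ_a(v)=\langle\nabla Q(f_a),\iota_v\rangle=2\Re\,v\cdot\Psi_{[-1]}(a).
\]
So $\xi=\Psi_{[-1]}$, and $\xi$ is Lipschitz. Finally, \eqref{eq:monoJ} follows from \eqref{eq:ab} and $\|f_a-f_b\|\ge|a-b|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moments}]
The measure $\lambda$ is given by a constant multiple of the form $da_1\wedge\dots\wedge da_d\wedge d\xi_1\wedge\dots\wedge d\xi_d$. For $s>0$ put $Z_{\alpha,\beta}(s)=\int a^\alpha\xi^\beta e^{-s\,a\cdot\xi}d\lambda$. Omit the factor $d\xi_j$ or $da_j$ from the integrand and apply Stokes' theorem. There is no boundary term, since $I\geq \kappa|a|^2/2$ and $d\xi$ is bounded. We find
\[
sZ_{\alpha+e_j,\beta}=\beta_jZ_{\alpha,\beta-e_j},\qquad sZ_{\alpha,\beta+e_j}=\alpha_jZ_{\alpha-e_j,\beta}.
\]
Thus $Z_{\alpha,\beta}=\delta_{\alpha\beta}\,\alpha!\,s^{-|\alpha|}Z_{0,0}$. In particular $Z_{0,0}'=-\frac ds Z_{0,0}$, so $Z_{0,0}=cs^{-d}$. Since $\xi$ has weight $-1$, we have $I(a)=\sum J_{i\bar j}(0)a_i\bar a_j+\OO(|a|^3)$. Letting $s\to\infty$ gives $c=1$. Now \eqref{eq:moments} follows from \eqref{eq:lambda} and the uniqueness of Laplace transforms.

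For uniqueness we use the kernel of Baouendi and Treves \cite{BT}. Let $\rho$ be a signed measure with compact support that annihilates every $a^\alpha\xi^\beta$. Expanding the exponential shows that, for $u\in C_c(\C^d)$,
\[
\int\Big(s^d\int u(b)\,e^{-s(a-b)\cdot(\xi(a)-\xi(b))}\,db\Big)d\rho(a)=0 .
\]
Substitute $b=a+v/\sqrt s$ and let $s\to\infty$. By \eqref{eq:monoJ} the inner expression converges boundedly to $u(a)c(a)$, where $c(a)=\int e^{-v\cdot d\xi_a(v)}dv$. This is the Gaussian integral of a quadratic form with positive definite real part, so $c$ is continuous and never zero. Hence $\rho=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sympl}]
Let $g_a=G\circ f_a$. Denote by $f^v,g^v$ the derivatives of $f_a,g_a$ with respect to $a$ in a direction $v$. By \eqref{eq:EL}, the function $f^v\cdot g^w-f^w\cdot g^v$ on $\T$ has no positive Fourier modes, and its mean is
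\[
v\cdot d\xi(w)-w\cdot d\xi(v)=\partial\db J(v,w).
\]
This function is also the value of $\sum dz_j\wedge dG_j=\partial\db Q$ on $(f^v,f^w)$, so it is purely imaginary. It is therefore constant. Evaluating at $\zeta=1$ gives $\Phi^*(\partial\db Q)=\partial\db J$. The right-hand side is nondegenerate, so $\Phi$ is a local diffeomorphism.

Suppose that $\Phi(a)=\Phi(b)$ with $a\ne b$. The function $u=(f_a-f_b)\cdot(g_a-g_b)$ is holomorphic for $1<|\zeta|\le\infty$ and smooth up to $\T$, and $u(1)=u'(1)=0$. By \eqref{eq:mono} and \eqref{eq:monoJ}, $\Re u\ge0$ and $\Re u(\infty)>0$. This contradicts Harnack's inequality $\Re u(r)\ge\frac{r-1}{r+1}\Re u(\infty)$ as $r\downarrow1$.
\end{proof}

We record a consequence, which for $d=1$ is the classical area theorem.

\begin{lemma}\label{lem:area}
In the complex case, for $j=1,\dots,d$,
\[
\int|d\bar z_j|_Q^2\,d\mu=\frac1{(d-1)!}\sum_{n\le1}n\int|\Phi_{j,[n]}|^2\,d\nu .
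\]
\end{lemma}

\begin{proof}
Let $\omega=\frac i{2\pi}\partial\db J=\frac i{2\pi}\sum da_l\wedge d\xi_l$, so that $\lambda=\omega^d/d!$. Let $\beta=\frac1{2\pi i}\bar\Phi_j\,d\Phi_j$. By Proposition~\ref{prop:sympl} and Stokes' theorem, the left-hand side equals
\[
\int_{I\le1}d\beta\wedge\frac{\omega^{d-1}}{(d-1)!}=\int_{I=1}\beta\wedge\frac{\omega^{d-1}}{(d-1)!}.
\]
The generator $X$ of the rotation $a\mapsto e^{i\theta}a$ satisfies $\omega(X,\cdot)=-dI/2\pi$. Contracting $\beta\wedge\omega^d=0$ with $X$ gives
\[
dI\wedge\beta\wedge\frac{\omega^{d-1}}{(d-1)!}=2\pi\beta(X)\,\frac{\omega^d}{d!}.
\]
So the boundary integral is $\frac1{(d-1)!}\int 2\pi\beta(X)\,d\nu$. Since $2\pi\beta(X)=\bar\Phi_j\sum_n n\Phi_{j,[n]}$, the statement follows from the invariance of $\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:counter}]
Let $Q=q(\log|z|^2)$, where $q$ is smooth and $q(s)=e^s$ for large $|s|$. We choose $q$ so that $q(s)-s/2$ attains its minimum exactly at $s=0$ and $s=5$, with $q''(0)=q''(5)$, and so that $q''>0$ outside $(1,4)$. Let $\phi=u(\log|z|^2)$, where $u$ is smooth, $0\le u\le1$, $u=1$ for $s\le1$ and $u=0$ for $s\ge4$. Monomials are orthogonal for every radial weight. Hence
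\[
\EE e^{tX_\phi}=\prod_{m\le k}\big(\EE_me^{tu}\big)^{h_m},
\]
where $\EE_m$ refers to the density proportional to $e^{(m+d)s-kq(s)}$ on $\R$.

Let $q_1^*$ and $q_2^*$ be the Legendre transforms of the restrictions of $q$ to $s\le1$ and $s\ge4$. For small $t$, Laplace's method gives
\[
F(t)=\int_0^1\Big(\max(q_1^*+t,q_2^*)-\max(q_1^*,q_2^*)\Big)(\tau)\,\frac{\tau^{d-1}d\tau}{(d-1)!}.
\]
The function $q_2^*-q_1^*$ is strictly increasing. It is smooth near $\tau=\frac12$, where it vanishes with derivative $5$. If $\tau(t)$ is its inverse, then $F'(t)=\tau(t)^d/d!$. So $F$ is smooth near $0$.

On the other hand, $\var X_\phi=\sum_m h_m\var_mu$. Put $j=m+d-k/2$, so that the density is proportional to $e^{js}e^{-k(q(s)-s/2)}$. The last factor concentrates equally at $0$ and $5$. Hence $\var_mu\le Ce^{-|j|/2}$, and $\var_mu\to e^{5j}/(1+e^{5j})^2$ for fixed $j$. Therefore $2^{d-1}(d-1)!\,k^{1-d}\var X_\phi$ tends to $\sum_je^{5j}/(1+e^{5j})^2$, with $j\in\Z$ along even $k$ and $j\in\Z+\frac12$ along odd $k$. The first sum is at least $\frac14$. The second is at most $2e^{-5/2}/(1-e^{-5})<\frac14$.
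\end{proof}

\section{The variance of $X_\phi$}\label{sec:var}

In this section we prove the following.

\begin{proposition}\label{prop:variance}
For real $\phi\in C_c^\infty(V)$ and the weights $e^{-kQ_k}$, we have $k^{1-d}\var X_\phi\to\sigma_Q^2(\phi)$.
\end{proposition}

\subsection{An identity for commutators}

Define operators on the polynomials by
\[
A_j=\sum_m\Pi_{m+1}z_j\Pi_m,\qquad D_j=\sum_m\Pi_{m-1}G_j^k\Pi_m,\qquad\NN=\sum_m m\,\Pi_m .
\]
Adjoints are taken block by block. For polynomials $p,q$, integration by parts gives
\[
k\langle G_j^kp,q\rangle=
\begin{cases}\langle\partial_jp,q\rangle+\langle p,\partial_jq\rangle,&V=\R^d,\\ \langle\partial_jp,q\rangle,&V=\C^d.\end{cases}
\]
Together with $z_j\PP_m\subset\PP_{m+1}$, this shows that
\begin{equation}\label{eq:band}
\begin{aligned}
V=\R^d:&\quad\Pi_{m+n}z_j\Pi_m=0\ \text{ for }|n|\ge2,&&\Pi_mG_j^k\Pi_m=0,\\
V=\C^d:&\quad\Pi_{m+n}z_j\Pi_m=0\ \text{ for }n\ge2,&&\Pi_{m+n}G_j^k\Pi_m=0\ \text{ for }n\ge0 .
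\end{aligned}
\end{equation}
Taking the part of top degree identifies $\HH_m$ with the homogeneous polynomials of degree $m$. Under this linear (not unitary) identification,
\begin{equation}\label{eq:weyl}
A_j=z_j,\qquad D_j=k^{-1}\partial_j .
\end{equation}
In particular the $A_j$ commute, and
\begin{equation}\label{eq:euler}
\sum_jA_jD_j=\frac{\NN}k,\qquad\sum_jD_jA_j=\frac{\NN+d}k .
\end{equation}

We call an operator $Y$ \emph{homogeneous} if, for some $r$, it is a finite sum of blocks $\Pi_{m+r}Y\Pi_m$. Such an operator has a polynomial kernel $Y(z,w)$, and we set
\[
\mathcal S(Y)=\iint|Y(z,w)|^2\,\Re\,(z-w)\cdot\big(G^k(z)-G^k(w)\big)\,e^{-kQ_k(z)-kQ_k(w)}\,dz\,dw .
\]
The kernel of $[\phi,Y]$ is $(\phi(z)-\phi(w))Y(z,w)$. So \eqref{eq:mono} gives, for every Lipschitz function $\phi$,
\begin{equation}\label{eq:lip}
\|[\phi,Y]\|_2^2\le\tfrac2\kappa\Lip(\phi)^2\,\mathcal S(Y).
\end{equation}

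\begin{proposition}\label{prop:key}
Let $Y$ be homogeneous, and put $\mathcal LY=\sum_j[A_j,[D_j,Y]]$. Then
\begin{equation}\label{eq:key}
\mathcal S(Y)=\begin{cases}2\Re\Tr Y^*\mathcal LY,&V=\R^d,\\[2pt] \Re\Tr Y^*\mathcal LY+\frac dk\|Y\|_2^2,&V=\C^d.\end{cases}
\end{equation}
If $Y=A^\alpha g(\NN)$, where $g$ has finite support, then $\mathcal LY=A^\alpha\tilde g(\NN)$ with
\begin{equation}\label{eq:gtilde}
k\,\tilde g(m)=m\big(g(m)-g(m-1)\big)+(m+d+|\alpha|)\big(g(m)-g(m+1)\big).
\end{equation}
\end{proposition}

\begin{proof}
Expanding the product in the definition of $\mathcal S$ gives
\[
\mathcal S(Y)=\Re\sum_j\Tr Y^*\big(G_j^kz_jY-z_jYG_j^k-G_j^kYz_j+YG_j^kz_j\big).
\]
Since $Y$ is homogeneous and $z_j$ preserves the polynomials, each trace is a finite sum of terms in which a block of $z_j$ that shifts the degree by $n$ meets a block of $G_j^k$ that shifts it by $-n$.

In the complex case only $n=1$ survives, by \eqref{eq:band}. It contributes
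\[
\sum_j\Tr Y^*\big(D_jA_jY-A_jYD_j-D_jYA_j+YD_jA_j\big)=\Tr Y^*\mathcal LY+\tfrac dk\|Y\|_2^2 .
\]
In the real case there is also the term $n=-1$, in which $A_j,D_j$ are replaced by $A_j^*,D_j^*$. Its complex conjugate is
\[
\sum_j\Tr Y^*\big(A_jD_jY-A_jYD_j-D_jYA_j+YA_jD_j\big)=\Tr Y^*\mathcal LY-\tfrac dk\|Y\|_2^2 .
\]
This proves \eqref{eq:key}.

Now let $Y=A^\alpha g(\NN)$. By \eqref{eq:euler}, the sums over $j$ of $A_jD_jY$, $YD_jA_j$, $A_jYD_j$ and $D_jYA_j$ act on $\HH_m$ as $k^{-1}A^\alpha$ times
\[
(m+|\alpha|)g(m),\quad(m+d)g(m),\quad m\,g(m-1),\quad(m+d+|\alpha|)g(m+1),
\]
respectively. This gives \eqref{eq:gtilde}.
\end{proof}

For $Y=K$ we find $\Tr K\mathcal LK=h_k(k+d)/k=dN_k/k$. Hence $\mathcal S(K)=2dN_k/k$ in both cases, and \eqref{eq:var} and \eqref{eq:lip} give
\begin{equation}\label{eq:apriori}
\var X_\phi\le\frac{2dN_k}{\kappa k}\Lip(\phi)^2\le Ck^{d-1}\Lip(\phi)^2 .
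\end{equation}

\subsection{The contribution of distant degrees}

In the real case let $P=1$. In the complex case let $P$ be the projection onto the entire functions in $L^2(e^{-kQ_k})$. The following lemma is proved in Section~\ref{sec:dbar}.

\begin{lemma}\label{lem:dbar}
Consider the complex case.
\begin{enumerate}
\item If $u$ is smooth, bounded and Lipschitz, then $\|(1-P)uP\|\le Ck^{-1/2}\Lip(u)$ in operator norm.
\item If $u\in C_c^\infty$ or $u=\bar z_j$, then, uniformly for $p\in\PP_{3k}$ with $\|p\|=1$,
\[
k\,\|(1-P)up\|^2=\int|\db u|_Q^2\,|p|^2e^{-kQ_k}+o(1).
\]
\end{enumerate}
\end{lemma}

Let $K_s$ be the projection onto $\PP_s$, for the same weight $e^{-kQ_k}$. Sum the second statement over an orthonormal basis of $\PP_s$ and apply Theorem~\ref{th:macro}. For $s-k$ fixed, this gives
\begin{equation}\label{eq:bulk}
k^{1-d}\,\|(1-P)uK_s\|_2^2\to\int|\db u|_Q^2\,d\mu .
\end{equation}

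For $\ell\ge1$ let $M_\ell=\frac1{2\ell}\sum_{s=k-\ell}^{k+\ell-1}K_s$. This operator acts on $\HH_m$ as a scalar $g_\ell(m)$, which equals $1$ for $m\le k-\ell$, equals $0$ for $m\ge k+\ell$, and is affine in between.

\begin{lemma}\label{lem:tail}
For $\phi\in C_c^\infty(V)$ there is a constant $C$ such that, for all $\ell$,
\[
\limsup_{k\to\infty}k^{1-d}\,\|P[\phi,M_\ell]P\|_2^2\le C/\ell .
\]
\end{lemma}

\begin{proof}
We first prove the bound with $z_j$ in place of $\phi$. For an operator $B$, let $B^{>L}$ be what remains of $B$ after subtracting all blocks $\Pi_{m+n}B\Pi_m$ with $|n|\le L$. We claim that, for $s-k$ fixed,
\begin{equation}\label{eq:tight}
\lim_{L\to\infty}\limsup_{k\to\infty}k^{1-d}\,\|(P[z_j,K_s]P)^{>L}\|_2^2=0 .
\end{equation}
We have $P[z_j,K_s]P=A_j\Pi_s-B^*$, where $B=(P-K_s)\bar z_jK_s$. In the real case $B=A_j\Pi_s$, and \eqref{eq:tight} is trivial. In the complex case we use
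\[
\|A_j\Pi_s\|_2^2=\|(1-K_s)z_jK_s\|_2^2=\|(1-K_s)\bar z_jK_s\|_2^2=\|(1-P)\bar z_jK_s\|_2^2+\|B\|_2^2 .
\]
The middle equality holds because both sides equal $\Tr K_s|z_j|^2K_s-\|K_sz_jK_s\|_2^2$. By Theorem~\ref{th:blocks}, \eqref{eq:bulk} and Lemma~\ref{lem:area},
\[
k^{1-d}\|B\|_2^2\to\frac1{(d-1)!}\sum_{n\ge1}n\int|\Phi_{j,[-n]}|^2d\nu .
\]
For each $n\geq1$, the operator $B$ has $n$ blocks that raise the degree by $n$. By Theorem~\ref{th:blocks} they account in the limit for the $n$-th term of this sum. This proves \eqref{eq:tight}.

By averaging over $s$, \eqref{eq:tight} also holds with $M_\ell$ in place of $K_s$. The blocks of $[z_j,M_\ell]$ are $(g_\ell(m)-g_\ell(m+n))\Pi_{m+n}z_j\Pi_m$, and $\sum_m(g_\ell(m)-g_\ell(m+n))^2\le n^2/2\ell$. So Theorem~\ref{th:blocks} and the smoothness of $\Phi$ give
\begin{equation}\label{eq:tailz}
\limsup_{k\to\infty}k^{1-d}\|P[z_j,M_\ell]P\|_2^2\le\frac1{2\ell}\sum_nn^2\int|\Phi_{j,[n]}|^2d\nu\le\frac C\ell .
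\end{equation}
In the real case the lemma follows, because $\|[\phi,M_\ell]\|_2^2\le\Lip(\phi)^2\sum_j\|[z_j,M_\ell]\|_2^2$.

In the complex case, write $T(u)=PuP$. By Lemma~\ref{lem:dbar},
\[
\|T(uv)-T(u)T(v)\|\le Ck^{-1}\Lip(u)\Lip(v).
\]
Let $y$ be a real linear function on $\C^d$, with norm $|y|$. Telescoping gives $\|T(e^{iy})-T(e^{iy/n})^n\|\le C|y|^2/k$ for all $n$. Since $T(e^{iy/n})$ is a contraction,
\[
\|[T(e^{iy}),M_\ell]\|_2\le n\|[T(e^{iy/n}),M_\ell]\|_2+C|y|^2k^{-1}\|M_\ell\|_2 .
\]
As $n\to\infty$, the first term tends to $\|P[y,M_\ell]P\|_2\le|y|\sum_j\|P[z_j,M_\ell]P\|_2$. We also have $\|M_\ell\|_2=\OO(k^{d/2})$. Integrating against the Fourier transform of $\phi$ therefore gives
\[
\|P[\phi,M_\ell]P\|_2\le C\sum_j\|P[z_j,M_\ell]P\|_2+\OO(k^{d/2-1}),
\]
and we conclude by \eqref{eq:tailz}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:variance}}

\begin{proof}
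By \eqref{eq:var},
\[
\var X_\phi=\|(1-P)\phi K\|_2^2+\|(P-K)\phi K\|_2^2 .
\]
The first term vanishes in the real case. In the complex case it gives the last term of \eqref{eq:sigma}, by \eqref{eq:bulk}.

For the second term, decompose the range of $P$ into $\HH_0,\dots,\HH_{k+\ell-1}$ and their orthogonal complement. On each summand $M_\ell$ is a scalar. Consider first the blocks $\Pi_{m'}\phi\Pi_m$ with $k-\ell<m\le k<m'<k+\ell$. By Theorem~\ref{th:blocks}, their total contribution divided by $k^{d-1}$ tends to
\[
\frac1{(d-1)!}\sum_{n\ge1}c_\ell(n)\int|(\phi\circ\Phi)_{[n]}|^2d\nu .
\]
Here $c_\ell(n)$ counts the pairs with $m'-m=n$, and it increases to $n$ as $\ell\to\infty$.

Every other block of $(P-K)\phi K$ connects two summands on which the values of $M_\ell$ differ by at least $\frac12$. So these blocks contribute at most $4\|P[\phi,M_\ell]P\|_2^2$. Let $k\to\infty$ and then $\ell\to\infty$, and apply Lemma~\ref{lem:tail}. Since $(\phi\circ\Phi)_{[n]}(a)=\widehat{\phi\circ f_a}(n)$, we obtain the first term of \eqref{eq:sigma}.
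\end{proof}

\section{Gaussian fluctuations}\label{sec:gauss}

We pass from the variance to the Laplace transform by varying the potential, as in \cite{J}.

\begin{proof}[Proof of Theorem \ref{th:free}]
Let $\Lambda_k(t)=\log\EE e^{t(X_\phi-\EE X_\phi)}$. Then $\Lambda_k(0)=\Lambda_k'(0)=0$, and $\Lambda_k''(t)$ is the variance of $X_\phi$ for the potential $Q-t\phi/k$. By Taylor's theorem, $\Lambda_k(t_k)=\frac12t_k^2\Lambda_k''(s_k)$ for some $|s_k|\le|t_k|$. For large $k$ the potentials $Q_k=Q-s_k\phi/k$ satisfy \eqref{eq:convex} with $\kappa/2$. So Proposition~\ref{prop:variance} gives \eqref{eq:szego}.

For small fixed $s$, the same proposition applies to $Q-s\phi$. It gives $k^{1-d}\Lambda_k''(ks)\to\sigma^2_{Q-s\phi}(\phi)$, and the convergence is bounded by \eqref{eq:apriori}. With Theorem~\ref{th:macro}, we see that for small $t$ the limit \eqref{eq:F} exists and equals
\[
F(t)=t\int\phi\,d\mu+\int_0^t(t-s)\,\sigma^2_{Q-s\phi}(\phi)\,ds .
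\]
We saw in the proof of Proposition~\ref{prop:loops} that $\Phi$ and $J$ depend smoothly on $s$. Hence $\sigma^2_{Q-s\phi}(\phi)$ is continuous in $s$, and the statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
For $\phi\in C_c^\infty$, the variance converges by Proposition~\ref{prop:variance}. Taking $t_k=tk^{-(d-1)/2}$ in \eqref{eq:szego} gives convergence of the Laplace transforms, and hence convergence in law.

A function $\phi\in C_c^1$ is a limit of functions $\phi_l\in C_c^\infty$ with $\Lip(\phi-\phi_l)\to0$. By \eqref{eq:apriori}, $k^{1-d}\var X_{\phi-\phi_l}\to0$ as $l\to\infty$, uniformly in $k$. Moreover, $\sigma_Q$ is a seminorm and $\sigma_Q(u)\le C\Lip(u)$. So both conclusions pass to the limit.
\end{proof}

\section{Asymptotic analysis of the recurrence matrices}\label{sec:rec}

In this section we prove Theorems~\ref{th:blocks} and~\ref{th:macro}. From Section~\ref{sec:var} we use only its first subsection.

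\subsection{Confinement}

\begin{lemma}\label{lem:conf}
There is an $R$ such that, for all $k\ge1$ and $p\in\PP_{3k}$,
\[
\int_{|z|>R}(1+|z|)^2|p|^2e^{-kQ_k}\le e^{-k}\|p\|^2 .
\]
\end{lemma}

\begin{proof}
Let $U$ be the cube $[-1,1]^d$ or the unit polydisc. Expanding $p$ in products of Legendre polynomials, or in monomials, gives $|p(z)|\le(C(1+|z|))^{3k}\|p\|_{L^2(U)}$. Choose $c_1,c_2>0$ such that $Q_k\le c_2$ on $U$ and $Q_k\ge c_1|z|-c_2$ everywhere. Then the integral is at most
\[
\|p\|^2\int_{|z|>R}\big(C^6(1+|z|)^8e^{2c_2-c_1|z|}\big)^k\,dz .
\]
It suffices to take $R$ large in terms of $c_1$, $c_2$ and $d$.
\end{proof}

It follows that $z_j$, $G_j^k$, $A_j$ and $D_j$ are bounded on $\PP_{3k}$, uniformly in $k$.

\begin{remark}\label{rem:hess}
Theorem~\ref{th:main} extends to every smooth $Q$ that tends to infinity and has $\Hess Q>0$ everywhere. Indeed, for $R$ and then $C$ large, let $\tilde Q$ be a regularized maximum of $Q$ and $C(|z|^2-4R^2)$ for $|z|\le3R$, and equal to the second function elsewhere. Then $\tilde Q$ satisfies \eqref{eq:convex} and agrees with $Q$ for $|z|\le R$. By convexity, $c_1$ and $c_2$ can be chosen for both potentials independently of $R$. By Lemma~\ref{lem:conf}, the two processes differ by at most $2N_ke^{-k}$ in total variation. So the theorem holds for $Q$, with variance $\sigma_{\tilde Q}^2(\phi)$.
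\end{remark}

\subsection{Asymptotic commutativity}

Fix a sequence $m=m(k)$ with $m/k\to\tau\in(0,1]$, and write $\Pi=\Pi_m$ and $h=h_m$. Note that $h$ is of order $k^{d-1}$. We call a sequence of operators \emph{negligible} if its Hilbert--Schmidt norm is $o(\sqrt h)$.

Let $\chi\in C_c^\infty(-1,1)$ be real and equal to $1$ near $0$. Put
\[
g(n)=\chi\Big(\frac{n-m}{\sqrt k}\Big),\qquad Y_j=A_j\,g(\NN),
\]
extended by zero on the orthogonal complement of the polynomials. The $Y_j$ are homogeneous and uniformly bounded, and they commute with each other.

\begin{lemma}\label{lem:comm}
The commutators $[\phi,Y_i]$ and $[\phi,Y_i^*]$, for $\phi$ Lipschitz, are negligible. So are $[Y_j^*,Y_i]$, $[D_j,Y_i]$ and $[D_j,Y_i^*]$.
\end{lemma}

\begin{proof}
The first and second differences of $g$ are $\OO(k^{-1/2})$ and $\OO(k^{-1})$. So $\tilde g=\OO(k^{-1})$ in \eqref{eq:gtilde}. The rank of $Y_i$ is $\OO(k^{d-1/2})$. Proposition~\ref{prop:key} therefore gives
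\[
\mathcal S(Y_i)=\OO(k^{d-3/2}).
\]
By \eqref{eq:lip}, $[\phi,Y_i]$ is negligible, uniformly over $\phi$ with bounded Lipschitz constant. Taking adjoints gives the same for $Y_i^*$.

The operators $[A_j^*,Y_i]$, $[D_j,Y_i]$ and $[D_j,Y_i^*]$ are sums of distinct blocks of $[\bar z_j,Y_i]$, $[G_j^k,Y_i]$ and $[G_j^k,Y_i^*]$, respectively. So they are negligible too. Finally,
\[
[Y_j^*,Y_i]=g(\NN)[A_j^*,Y_i]+[g(\NN),Y_i]A_j^*,
\]
and the last term has norm $\OO(k^{-1/2})$ and rank $\OO(k^{d-1/2})$.
\end{proof}

For a polynomial $u$ in $(a,\bar a)$, let $u(Y)$ be obtained by substituting $Y_j$ and $Y_j^*$ in some fixed order. If $u$ has weight $n$, then $u(Y)$ maps $\HH_m$ into $\HH_{m+n}$. Below, $\langle\cdot,\cdot\rangle_2$ is the Hilbert--Schmidt inner product.

\begin{lemma}\label{lem:joint}
Every subsequence has a further subsequence for which there is a probability measure $\gamma$ on $\C^d\times V$, with compact support, such that
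\begin{equation}\label{eq:joint}
h^{-1}\big\langle\phi\,u(Y)\Pi,\ \psi\,v(Y)\Pi\big\rangle_2\to\int\phi(z)u(a)\,\overline{\psi(z)v(a)}\,d\gamma(a,z)
\end{equation}
for all polynomials $u,v$ and all continuous $\phi,\psi$ with at most linear growth.
\end{lemma}

\begin{proof}
Let $z^R$ be the point of the ball $\{|z|\le R\}$ nearest to $z$. The operators $Y_j$, $z_j^R$ and their adjoints are uniformly bounded, and their commutators are negligible by Lemma~\ref{lem:comm}. Pass to a subsequence along which $h^{-1}\Tr\Pi W\Pi$ converges for every word $W$ in these operators. Since $|\Tr\Pi B\Pi|\le\sqrt h\,\|B\|_2$, the limit does not depend on the order of the letters.

We obtain a functional $L$ on polynomials in $a,\bar a,z,\bar z$. It satisfies $L(1)=1$ and, for every polynomial $w$,
\[
L(|w|^2)\ge0,\qquad L(|a|^2|w|^2)\le CL(|w|^2),\qquad L(|z|^2|w|^2)\le R^2L(|w|^2).
\]
So the coordinates act as commuting bounded normal operators on the Hilbert space defined by $L$. By the spectral theorem, $L$ is given by a probability measure $\gamma$ on $\{|a|^2\le C,\ |z|\le R\}$.

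This proves \eqref{eq:joint} when $\phi$ and $\psi$ are polynomials in $z^R$ and its conjugate. By uniform approximation it holds for continuous functions of $z^R$. By Lemma~\ref{lem:conf} we may then replace $z^R$ by $z$.
\end{proof}

Since $G^k-G\to0$ uniformly, we may also use $G_j^k$ on the left of \eqref{eq:joint} and $G_j$ on the right.

\subsection{Identification of the limit}

Let $\rho$ be the law of $a$ under $\gamma$.

\begin{lemma}\label{lem:graph}
The measure $\rho$ is $\T$-invariant, and $z=\Phi(a)$ holds $\gamma$-almost everywhere.
\end{lemma}

\begin{proof}
Let $u$ be a polynomial of weight $n$. If $n\ne0$, then $\langle u(Y)\Pi,\Pi\rangle_2=0$. So $\rho$ is invariant. Moreover, \eqref{eq:band} and \eqref{eq:joint} give
\begin{align}
\int(z_j-a_j)\,\overline{u(a)}\,d\gamma&=0&&\text{if }n\ge1,\label{eq:c1}\\
\int G_j(z)\,\overline{u(a)}\,d\gamma&=0&&\text{if }n=0,\text{ and in the complex case if }n\ge0.\label{eq:c2}
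\end{align}
By approximation, both hold for all continuous $u$ of weight $n$.

By \eqref{eq:euler}, $\int a\cdot G(z)\,d\gamma=\lim h^{-1}\sum_j\Tr\Pi D_jA_j\Pi=\tau$. By \eqref{eq:band}, $\Pi G_j^kz_j\Pi$ equals $D_jA_j\Pi$ in the complex case and $(D_jA_j+D_j^*A_j^*)\Pi$ in the real case. So $\int z\cdot G(z)\,d\gamma$ equals $\tau$ and $2\tau$, respectively. In both cases
\[
\int(z-\iota(a))\cdot G(z)\,d\gamma=0 .
\]
The smooth function $\Phi-\iota$ has only components of weight $n\le0$, and in the real case only one of weight $0$. Thus \eqref{eq:c2} gives $\int(\Phi(a)-\iota(a))\cdot G(z)\,d\gamma=0$. Subtracting, we find
\begin{equation}\label{eq:c3}
\int(z-\Phi(a))\cdot G(z)\,d\gamma=0 .
\end{equation}

Next, $\Phi_{[1]}(a)=a$ and $\Phi_{[n]}=0$ for $n\ge2$. So \eqref{eq:c1} and the invariance of $\rho$ give $\int(z-\Phi(a))\cdot\Psi_{[-n]}(a)\,d\gamma=0$ for $n\ge1$. By \eqref{eq:EL}, these are all the components of $\Psi$ in the complex case. In the real case the remaining ones are their complex conjugates, and $z-\Phi(a)$ is real. Hence $\int(z-\Phi(a))\cdot\Psi(a)\,d\gamma=0$. Together with \eqref{eq:c3}, this gives
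\[
\int(z-\Phi(a))\cdot\big(G(z)-G(\Phi(a))\big)\,d\gamma=0 .
\]
The statement now follows from \eqref{eq:mono}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:blocks}]
We work along a subsequence as in Lemma~\ref{lem:joint}. Say that a sequence of operators $B$ \emph{represents} $u\in L^2(\rho)$ if there are polynomials $u_l\to u$ in $L^2(\rho)$ such that
\[
\lim_{l\to\infty}\limsup_{k\to\infty}h^{-1}\|B-u_l(Y)\Pi\|_2^2=0 .
\]
This notion has the following properties.
\begin{enumerate}
\item If $B$ and $B'$ represent $u$ and $u'$, then $h^{-1}\langle B,B'\rangle_2\to\int u\,\overline{u'}\,d\rho$. This follows from \eqref{eq:joint}.
\item The sequence $\phi\Pi$ represents $\phi\circ\Phi$. Indeed, \eqref{eq:joint} and Lemma~\ref{lem:graph} give $h^{-1}\|(\phi-v(Y))\Pi\|_2^2\to\int|\phi\circ\Phi-v|^2d\rho$ for every polynomial $v$.
\item If $B$ represents $u$, then $\Pi_{m+n}B$ represents $u_{[n]}$, by the invariance of $\rho$. For a polynomial $v$, the sequence $v(Y)B$ represents $vu$, by Lemma~\ref{lem:comm}.
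\item If $B$ represents $u$ and has range in $\PP_{3k}$, then $D_jB$ represents $\xi_ju$. To see this, note that $D_j\Pi=\Pi_{m-1}G_j^k\Pi$ represents $\xi_j$, by properties 2 and 3 and \eqref{eq:EL}. By Lemma~\ref{lem:comm} and property 3, $D_ju_l(Y)\Pi$ then represents $\xi_ju_l$. Now let $l\to\infty$, using that $D_j$ is uniformly bounded on $\PP_{3k}$.
\end{enumerate}
The first three properties give both limits in the theorem, with $\rho$ in place of $\nu_\tau$.

It remains to identify $\rho$. For large $k$ we have $A^\alpha D^\beta\Pi=Y^\alpha D^\beta\Pi$, and this sequence represents $a^\alpha\xi^\beta$. Hence
\[
\int a^\alpha\xi^\beta\,d\rho=\lim h^{-1}\Tr\Pi A^\alpha D^\beta\Pi .
\]
A trace does not depend on the inner product, so we can compute it from \eqref{eq:weyl} in the basis of monomials. It vanishes unless $\alpha=\beta$. For $\alpha=\beta$ it equals
\[
k^{-|\alpha|}\,\alpha!\sum_{|\eta|=m}\ \prod_j\binom{\eta_j}{\alpha_j}=k^{-|\alpha|}\,\alpha!\binom{m+d-1}{|\alpha|+d-1}.
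\]
After division by $h$, this tends to the right-hand side of \eqref{eq:moments}. So $\rho=\nu_\tau$ by Proposition~\ref{prop:moments}. The limits do not depend on the subsequence, and the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:macro}}

\begin{proof}
Writing $m=\lfloor\tau k\rfloor$, we have
\[
k^{-d}\,\EE X_\phi=\int_0^{1+1/k}k^{1-d}\Tr\Pi_m\phi\Pi_m\,d\tau .
\]
The integrand is bounded. By Theorem~\ref{th:blocks}, for $0<\tau\le1$ it converges to $\frac{\tau^{d-1}}{(d-1)!}\int\phi\circ\Phi\,d\nu_\tau$. The statement follows from \eqref{eq:lambda}.
\end{proof}

\section{Asymptotic analysis of $P$}\label{sec:dbar}

We use H\"ormander's estimate \cite{Ho,De} in the following form. Let $W$ be smooth and strictly plurisubharmonic on $\C^d$, and let $\theta$ be a $\db$-closed $(0,1)$-form with $\int|\theta|_W^2e^{-W}<\infty$. Then there is a solution of $\db v=\theta$ with $\int|v|^2e^{-W}\le\int|\theta|_W^2e^{-W}$.

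\begin{proof}[Proof of Lemma \ref{lem:dbar}]
Let $p$ be entire, with $p$ and $up$ in $L^2(e^{-kQ_k})$. Then $(1-P)up$ is the solution of $\db v=p\,\db u$ with the smallest norm. Hence
\[
k\,\|(1-P)up\|^2\le\int|\db u|_{Q_k}^2\,|p|^2e^{-kQ_k}.
\]
This proves the first statement and the upper bound in the second.

For the lower bound, let $\eta(z)$ be the maximizer in \eqref{eq:norm} for $\theta=\db u(z)$, multiplied by a cutoff $\chi\in C_c^\infty$. We take $0\le\chi\le1$, with $\chi=1$ for $|z|\le R$. Let $\delta_j=-\partial_j+kG_j^k$ be the formal adjoint of $\db_j$, and put $v=\sum_j\delta_j(\eta_jp)$. Then $Pv=0$, and
\[
\langle up,v\rangle=\int\chi\,|\db u|_Q^2\,|p|^2e^{-kQ_k}.
\]
Since $[\db_j,\delta_i]=k(Q_k)_{i\bar j}$, integration by parts gives, for $\|p\|=1$,
\begin{align*}
\|v\|^2&=k\sum_{i,j}\big\langle(Q_k)_{i\bar j}\,\eta_ip,\eta_jp\big\rangle+\sum_{i,j}\big\langle p\,\db_j\eta_i,\ p\,\db_i\eta_j\big\rangle\\
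&=k\int\chi^2\,|\db u|_Q^2\,|p|^2e^{-kQ_k}+o(k).
\end{align*}
Therefore
\[
k\,\|(1-P)up\|^2\ge2\Re\langle up,v\rangle-k^{-1}\|v\|^2=\int(2\chi-\chi^2)\,|\db u|_Q^2\,|p|^2e^{-kQ_k}+o(1).
\]
For $p\in\PP_{3k}$, Lemma~\ref{lem:conf} allows us to replace $2\chi-\chi^2$ by $1$. All errors are uniform in $p$, which completes the proof.
\end{proof}

\end{document}
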